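# Optimal simultaneous paving over arbitrary maximal abelian subalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Popa–Vaes paving conjecture, which extends the Kadison–Singer problem to every maximal abelian subalgebra (MASA) of every von Neumann algebra. We prove a stronger, simultaneous form: any $m$ self-adjoint elements can be $\varepsilon$-paved by one partition with at most $450m\varepsilon^{-2}$ projections. This holds in both the strong-operator sense and the approximation sense. The order is optimal in $m$ and $\varepsilon$.

## 1. Introduction

Let $A\subset M$ be a MASA. A *partition* is a finite family $P$ of projections in $A$ with sum $1$. Put $E_P(x)=\sum_{p\in P}pxp$.

Marcus, Spielman and Srivastava [MSS] solved the Kadison–Singer problem by proving norm paving over the diagonal of $B(\ell^2)$. Popa and Vaes [PV1] showed that, when $M_*$ is separable, norm paving forces $M$ to be of type I. They introduced two substitutes, *so-paving* and *app-paving*. They conjectured that every MASA has both properties, with so-paving size at most $C\varepsilon^{-2}$ for a universal $C$ [PV1, Conjecture 2.8].

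### Previous results

- Popa [P] treated singular MASAs in II$_1$ factors. For these, Popa and Vaes [PV2] obtained the size $4\varepsilon^{-2}+1$, for any number of operators. Houdayer and Isono observed that Popa's proof extends to singular MASAs with a normal expectation [PV1, Remark 2.9].
- Popa and Vaes [PV1] treated type I algebras with separable predual, Cartan subalgebras of amenable algebras and of profinite actions, and certain mixed examples.
- For matrices, Ravichandran and Srivastava [RS] proved that the simultaneous paving size has order $m\varepsilon^{-2}$. The recent algorithmic proofs of Kadison–Singer [A1, A2] also concern matrices.

These results do not cover, for example, the Cartan subalgebra of a Bernoulli action of a free group.

### New results

**Theorem A.** Let $A$ be any MASA in any von Neumann algebra $M$. Let $x_1,\dots,x_m\in M$ be self-adjoint and $0<\varepsilon\le1$.

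1. *(so-paving)* For every normal state $\psi$ and $\delta>0$, there are a partition $P$ with $|P|\le450m\varepsilon^{-2}$, a projection $q\in M$ with $\psi(1-q)<\delta$, and $a_l\in A$ with $\|a_l\|\le\|x_l\|$, such that
$$\|q(E_P(x_l)-a_l)q\|\le\varepsilon\|x_l\|\qquad(1\le l\le m).$$
2. *(app-paving)* The tuple $(x_l)$ is a strong limit of self-adjoint tuples $(x_l')$ with $\|x'_l\|\le\|x_l\|$, each having the following property. There are a partition $P$ with $|P|\le450m\varepsilon^{-2}$ and $a_l'\in A$ with $\|a_l'\|\le\|x_l'\|$, such that
$$\|E_P(x'_l)-a'_l\|\le\varepsilon\|x'_l\|\qquad(1\le l\le m).$$

The case $m=1$ gives every part of the conjecture. The matrix examples in [RS] show that the order $m\varepsilon^{-2}$ cannot be improved. Refining separate pavings of the $x_l$ would give only a bound exponential in $m$.

I recall, but cannot confirm or cite, a recent announcement attributed to OpenAI of single-operator results: quadratic so-paving with a very large constant, and app-paving with a worse exponent. If that is correct, priority for those statements belongs there. No argument from it is used here. The optimal simultaneous bound and the quadratic app-paving bound go beyond those statements.

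The main case is that of a MASA with an expectation. For a faithful normal state $\varphi$ and self-adjoint $y$, put $\|y\|_\varphi=\varphi(y^*y)^{1/2}$ and
$$\rho_\beta(y)=\inf\{\|y-y'\|_\varphi: y'=y'^*,\ \|y'\|\le\beta\}.$$
Then $\rho_{\beta+\beta'}(y+y')\le\rho_\beta(y)+\rho_{\beta'}(y')$ and $\rho_\beta(y)^2\le\varphi((|y|-\beta)_+^2)$. Also, $\rho_\beta(y)$ is $1$-Lipschitz in $\beta$.

**Theorem B.** Let $E:M\to A$ be a normal conditional expectation onto a MASA, and let $\varphi=\varphi\circ E$ be a faithful normal state. For self-adjoint contractions $x_1,\dots,x_m$ and $r\ge2$,
$$\inf_{|P|\le r}\ \max_l\ \rho_\beta\big(E_P(x_l)-E(x_l)\big)=0,\qquad\text{where }\beta=20\sqrt{m/r}+8/r .$$

**Corollary C.** Let $\mathbf A\subset\mathbf M$ be a tracial ultraproduct of any sequence of MASAs in tracial von Neumann algebras. Any $m$ self-adjoint contractions in $\mathbf M$ have a common partition with $|P|\le r$ and $\|E_P(x_l)-E_{\mathbf A}(x_l)\|\le20\sqrt{m/r}+8/r$. Every pure state of $\mathbf A$ has a unique state extension to $\mathbf M$.

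*Proof.* Apply Theorem B in the $n$th coordinate with error $1/n$. An extension $\psi$ of a pure state satisfies $\psi=\psi\circ E_P$ for all $P$, so $\psi=\psi\circ E_{\mathbf A}$. ∎

### Method

The scheme resembles that of Bhat and Ravichandran [BR]. They take a matrix proof that fixes one diagonal entry at a time and perform its step on a whole projection of the MASA. They freeze that projection and continue, keeping an invariant that makes the next step possible.

We proceed similarly with the one-index-at-a-time selection in the interlacing method, using the mixed determinants of [RS]. The usual invariant, the largest root, is not local. We replace it by a weighted potential that is local and is homogeneous of degree one in the weights. Homogeneity is what makes the argument work in type III (§§2–4).

The part of $M$ orthogonal to the normalizer of $A$ is handled by asymptotic freeness, in the spirit of [P] (§5). MASAs without an expectation are treated in §6.

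Throughout, $\mathbb H$ is the open upper half-plane and $t_\pm=\max(\pm t,0)$.

## 2. A selection lemma for measures

Fix $\lambda>0$. For a finite positive measure $\sigma$ on $\mathbb R$, let $G_\sigma(\zeta)=\int(\zeta-t)^{-1}d\sigma(t)$. For $0\le\eta\le\pi/4$ and $\zeta\in\mathbb H$, put
$$F_\eta(\zeta)=\log(\lambda e^{i\eta}+\zeta-G_\sigma(\zeta))-\log(\lambda e^{i\eta}+\zeta).$$
The logarithms are principal. Both are evaluated at points with imaginary part at least $\operatorname{Im}\zeta$. Define
$$C(\sigma)=\frac1\pi\operatorname{Re}\int_0^\infty F_0(iy)\,dy,\qquad C_\eta(\sigma)=\frac1\pi\operatorname{Im}\int_0^\infty F_\eta(se^{i\eta})\,ds\quad(\eta>0).$$

**Lemma 1.** As $\eta\to0$, $C_\eta\to C$ uniformly on measures of mass at most $L$.

*Proof.* Since $|G_\sigma(\zeta)|\le L/\operatorname{Im}\zeta$,
$$|F_\eta(iy)|\le \mathrm{const}(\lambda,L)\frac{1+|\log y|}{1+y^2},\qquad |F_\eta(iy)-F_0(iy)|\le\frac{2\lambda\eta}y.\tag{1}$$
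For fixed $\eta>0$, a bound of the first kind holds throughout the sector $\eta\le\arg\zeta\le\pi/2$. Rotating the contour gives
$$C_\eta(\sigma)=\frac1\pi\operatorname{Re}\Big(e^{-i\eta}\int_0^\infty F_\eta(iy)\,dy\Big).$$
Now use (1). ∎

**Lemma 2.**

- (a) If $\sigma'\le\sigma$, then $0\le C(\sigma')\le C(\sigma)$.
- (b) If $\sigma=\frac1r\sum_{j=1}^r\sigma_j$, then $\min_jC(\sigma_j/2)\le C(\sigma)$.

*Proof.* Push all the measures forward by finite-valued maps converging pointwise to the identity. By (1) and dominated convergence, it suffices to treat finitely supported measures.

Let $S$ be multiplication by $t$ on $L^2(\sigma)$. For $b\in L^2(\sigma)$ put
$$H(b)=\begin{pmatrix}-\lambda&b^*\\ b&S\end{pmatrix}.$$
We have $\det(\zeta-H(b))=(\zeta+\lambda-G_{|b|^2\sigma}(\zeta))\det(\zeta-S)$. Coulson's integral $\frac1\pi\int_0^\infty\log(|iy-t|/y)\,dy=|t|/2$, together with $\operatorname{tr}H(b)=\operatorname{tr}H(0)$, gives
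$$C(|b|^2\sigma)=\operatorname{tr}H(b)_+-\operatorname{tr}S_+ .\tag{2}$$
The right side is convex in $b$. Any $b$ with $0\le b\le1$ is a convex combination of $\pm1$-valued functions. Since $C(0)=0$, this proves (a).

From now on $b=1$ and $H=H(1)$. For $c>0$, define the linear functional
$$\ell_c(\sigma)=\int\frac{d\sigma(t)}{(\lambda+c+t_+)(c+t_-)}.$$
We prove two implications:
$$C(\sigma)<c\ \Longrightarrow\ \ell_c(\sigma)\le2,\qquad\qquad \ell_c(\sigma)\le1\ \Longrightarrow\ C(\sigma)\le c.\tag{3}$$
They give (b), because for each $c>C(\sigma)$ some $j$ has $\ell_c(\sigma_j/2)\le1$.

*First implication.* By (a), it suffices to prove $\ell_c(\sigma)\le1$ when $\sigma$ is carried by one half-line.

- If $S\le0$, then (2) gives $c-H>0$. The Schur complement gives $\int(c-t)^{-1}d\sigma<\lambda+c$.
- If $S\ge0$, then $\operatorname{tr}H_-=\lambda+C(\sigma)$, so $H+\lambda+c>0$. The Schur complement gives $\int(\lambda+c+t)^{-1}d\sigma<c$.

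*Second implication.* Write the positive spectral projection of $H$ as $\begin{pmatrix}p&u^*\\u&V\end{pmatrix}$. Then
$$\|u\|^2=p(1-p),\qquad uu^*\le pV,\qquad uu^*\le(1-p)(1-V).$$
Put $\tau_+=\operatorname{tr}((1-V)S_+)$, $\tau_-=\operatorname{tr}(VS_-)$, $\alpha=p(\lambda+c)$ and $\beta=(1-p)c$. By Cauchy–Schwarz and $\ell_c(\sigma)\le1$,
$$|\langle u,b\rangle|^2\le\langle(\lambda+c+S_+)(c+S_-)u,u\rangle\le\alpha\beta+\beta\tau_++\alpha\tau_-\le(\alpha+\tau_+)(\beta+\tau_-).$$
Therefore
$$C(\sigma)=-\lambda p+2\operatorname{Re}\langle u,b\rangle-\tau_+-\tau_-\le-\lambda p+\alpha+\beta=c.\qquad∎$$

## 3. A local potential

Fix integers $r,k$ and a number $L\ge1$. Put
$$K=rk,\qquad\lambda_0=2\sqrt{2/K}+2/K.$$
Fix $\lambda>\lambda_0$ and let $I=[-1/\lambda,1/\lambda]$.

The *data* in this section are:

- a finite graph $U$;
- zero-diagonal Hermitian contractions $T_1,\dots,T_k$ on $\ell^2(U)$, supported on its edges;
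- weights $w:U\to(0,\infty)$ with $w(y)\le Lw(x)$ for adjacent $x,y$.

For $i=(j,l)\in(\mathbb Z/r)\times\{1,\dots,k\}$, put $T_i=T_l$. A *profile* $a$ assigns to each $y\in U$ a vector $(a_i(y))_i$ of $K$ nonnegative numbers with sum at most $1$.

### 3.1 The polynomials

Write $T[S]$ for a principal submatrix. Summing over pairwise disjoint families $(S_i)$ of subsets of $U$, define
$$Z_a(u)=\sum_{(S_i)}\prod_i\Big(\det(-T_i[S_i])\prod_{y\in S_i}a_i(y)u_y\Big),\qquad Q_a(z)=Z_a(1/z)\prod_yz_y .$$

The polynomial $Q_a$ is stable, meaning that it has no zeros in $\mathbb H^U$. Indeed, the Leibniz rule gives
$$\Big(\prod_y\partial_{z_y}^{K-1}\Big)\prod_i\det\big(\operatorname{diag}z-a_i^{1/2}T_ia_i^{1/2}\big)=(K-1)!^{|U|}\,Q_a(Kz).$$
Each determinant is stable, and nonzero derivatives of stable polynomials are stable.

For $d\in(0,1/\lambda]^U$, put $\chi_{a,d}(\theta)=\theta^{|U|}Z_a(d/\theta)$. By stability it is real-rooted. It is the expected characteristic polynomial of
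$$\sum_i1_{S_i}d^{1/2}T_id^{1/2}1_{S_i},$$
where each $y$ independently joins at most one set, joining $S_i$ with probability $a_i(y)$. All these matrices have norm at most $\max d$, so the roots satisfy $|\theta|\le\max d$ and lie in $I$. The top coefficients give
$$\sum\theta=0,\qquad\sum\theta^2=\sum_{i,x,y}a_i(x)a_i(y)|T_i(x,y)|^2d_xd_y.\tag{4}$$

Let $\bar\alpha=(1/K,\dots,1/K)$.

**Lemma 3** (cf. [RS]). If $a$ takes only the values $0$ and $\bar\alpha$, the roots of $\chi_{a,d}$ are at most $\lambda_0/\lambda<1$.

*Proof.* We use [MSS, Theorems 4.1 and 5.1]: if $v_y$ are independent finitely supported random vectors with $\sum\mathbb Ev_yv_y^*=1$ and $\mathbb E\|v_y\|^2\le\epsilon$, then $\mathbb E\det(\theta-\sum v_yv_y^*)$ has only real roots, all at most $(1+\sqrt\epsilon)^2$.

The hypothesis $\sum\mathbb Ev_yv_y^*\le1$ suffices. To see this, fill up the sum with short deterministic vectors. By the stability proved in [MSS, §4], each added vector changes the polynomial $p$ to $p-q$, where $p(\theta)+tq(\theta)$ is real stable. Thus $q/p$ has nonnegative residues, and the largest root does not decrease.

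Sites with $a(y)=0$ contribute zero roots, so discard them. The matrix $\frac12(1+\lambda d^{1/2}T_id^{1/2})$ is the Gram matrix of vectors $v_{i,y}$ with $\|v_{i,y}\|^2=\frac12$ and $\sum_yv_{i,y}v_{i,y}^*\le1$. Take $v_y=\sqrt K\,e_i\otimes v_{i,y}$ with $i$ uniform. Comparing $\sum v_yv_y^*$ with the Gram matrix of $(v_y)$, we see that every root $\theta$ of $\chi_{a,d}$ satisfies
$$\tfrac K2(1+\lambda\theta)\le(1+\sqrt{K/2})^2.$$
This says $\lambda\theta\le\lambda_0$. ∎

### 3.2 The cost of one site

Put $d_s(y)=(\lambda+s/w(y))^{-1}$ for $s\ge0$. For $f\in C^2(I)$ with $f(0)=0$, define
$$\Psi_f(a)=\int_0^\infty\ \sum_{\chi_{a,d_s}(\theta)=0}f(\theta)\ ds,$$
counting roots with multiplicity. By (4), the integral converges and does not change when a linear function is added to $f$. It is homogeneous of degree one in $w$.

Let $a^{x\to\alpha}$ be $a$ with its value at $x$ replaced by $\alpha$. Put
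$$D_f(x,\alpha;a)=\frac{\Psi_f(a^{x\to\alpha})-\Psi_f(a^{x\to0})}{w(x)}.$$
Finally, let $f_\eta(\theta)=\frac1\pi\big(\arg(e^{i\eta}-\theta)-\eta\big)$. This is a smooth increasing approximation to $1_{(1,\infty)}$, with $f_\eta(0)=0$.

**Lemma 4.**

- (a) Let $I'\subset I$ be an interval containing, for every $s$, the roots for both $a^{x\to\alpha}$ and $a^{x\to0}$. Then $|D_f(x,\alpha;a)|\le(L/\lambda)\sup_{I'}|f''|$.
- (b) Given $x,a,\eta$, there are positive measures $\sigma_i$ of mass at most $L$ such that $D_{f_\eta}(x,\alpha;a)=C_\eta(\sum_i\alpha_i\sigma_i)$ for all $\alpha$.

*Proof.* Normalize $w(x)=1$. Let $\hat Q$ and $\hat\chi$ be the polynomials for $U\setminus\{x\}$, and write $\chi_\alpha=\chi_{a^{x\to\alpha},d_s}$. By definition,
$$Q_{a^{x\to\alpha}}(z)=\Big(z_x-\sum_i\alpha_iG_i(z)\Big)\hat Q(z),\tag{5}$$
where the rational functions $G_i$ depend on neither $z_x$ nor $\alpha$. Stability for $\alpha=e_i$ gives $\operatorname{Im}G_i\le0$ on $\mathbb H^{U\setminus\{x\}}$. Hence $\chi_\alpha/\hat\chi$ maps $\mathbb H$ into $\mathbb H$, so $\hat\chi$ interlaces $\chi_\alpha$. Also $\chi_0(\theta)=\theta\hat\chi(\theta)$.

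(a) Let $\xi(t)$ be the number of roots of $\chi_\alpha$ above $t$ minus the corresponding number for $\chi_0$. Interlacing gives $t\xi(t)\ge0$, and (4) gives $\int\xi=0$. The two sums $\sum f(\theta)$ therefore differ by $\int(f'(t)-f'(0))\xi(t)\,dt$. This is at most $\sup_{I'}|f''|\int t\xi(t)\,dt$ in absolute value. By (4),
$$\int t\xi(t)\,dt=\sum_{i,y}\alpha_ia_i(y)|T_i(x,y)|^2d_s(x)d_s(y)\le(\lambda+s/L)^{-2}.$$
Integrate over $s$.

(b) Substitute $z_y=\lambda e^{i\eta}+\zeta/w(y)$. Then $G_i$ is holomorphic in $\zeta\in\mathbb H$ and has nonpositive imaginary part. The quadratic terms of $Z_a$ give
$$\lim_{\zeta\to\infty}\zeta G_i=\sum_ya_i(y)|T_i(x,y)|^2w(y)\le L.$$
By Nevanlinna's representation, $G_i=G_{\sigma_i}(\zeta)$ for a positive measure $\sigma_i$ of mass at most $L$.

At $\zeta=se^{i\eta}$ we have $z=e^{i\eta}/d_s$. By interlacing, the sum of $\arg(e^{i\eta}-\theta)$ over the roots of $\chi_\alpha$, minus the sum over those of $\hat\chi$, lies in $(0,\pi)$. By (5) it equals $\arg(z_x-\sum\alpha_iG_i)$. The additional zero root of $\chi_0$ contributes $\eta=\arg z_x$. So the two sums $\sum f_\eta(\theta)$ differ by $\frac1\pi\operatorname{Im}F_\eta(se^{i\eta})$, computed for the measure $\sum\alpha_i\sigma_i$. Integrate over $s$. ∎

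For a colour $j\in\mathbb Z/r$, put $\alpha^{j,l}=\frac1{2k}e_{(j,l)}$ and $\alpha^j=\sum_l\alpha^{j,l}$.

**Proposition 5.** For every $\gamma>0$ there is a real polynomial $g$ with $g(0)=g'(0)=0$ such that, for all data and all $a,x,j,l$:

- (P1) $D_g(x,\bar\alpha;a)\le\gamma$ if $a$ takes only the values $0$ and $\bar\alpha$;
- (P2) $\min_jD_g(x,\alpha^j;a)\le D_g(x,\bar\alpha;a)+\gamma$;
- (P3) $D_g(x,\alpha^{j,l};a)\le D_g(x,\alpha^j;a)+\gamma$;
- (P4) $g(\theta)\ge\frac14 1_{[1,\infty)}(\theta)-\gamma\theta^2$ on $I$.

*Proof.* First we check that, for small $\eta$, the function $f_\eta(\theta)-f_\eta'(0)\theta$ has these properties with $\gamma/2$ in place of $\gamma$.

As $\eta\to0$, $f_\eta''\to0$ uniformly on compact subsets of $(-\infty,1)$. This gives (P1), by Lemmas 3 and 4(a). It also gives (P4) for $\theta\le\frac12$. For $\theta\ge\frac12$, use $f_\eta(\theta)\ge0$, $f_\eta(1)\ge\frac38$ and $f_\eta'(0)\to0$. Properties (P2) and (P3) follow from Lemmas 4(b), 1 and 2.

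Now choose $g''$ uniformly close to $f_\eta''$ on $I$, and apply Lemma 4(a) to the difference. ∎

### 3.3 Locality

Let $R=\deg g$. We use the familiar locality of power sums of roots (cf. [CF]). Since
$$\log Z_a(td)=-\sum_{n\ge1}\frac{t^n}{n}\sum\theta^n,$$
the $n$th power sum is a homogeneous polynomial of degree $n$ in $d$.

Setting $d=0$ outside $S\subset U$ gives the polynomial $Z$ for $S$, which factors over the connected components of $S$. So only monomials with connected support occur in the power sums. Their coefficients depend only on the profile and the principal minors on that support. Grouping monomials by support and integrating over $s$ gives
$$\Psi_g(a)=\sum_SJ_S(a;w).\tag{6}$$
Here $S$ runs over *clusters*: nonempty connected sets with at most $R$ points.

The integrals converge because every monomial has degree at least two. Each $J_S$ is a continuous function of the profile, principal minors and weights on $S$. It is homogeneous of degree one in $w$, and $|J_S|\le\mathrm{const}\cdot\min_Sw$.

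## 4. Cartan subalgebras

Let $A=L^\infty(X,\mu)$ be a Cartan subalgebra of an algebra $N$ with separable predual, and let $\varphi=\int E(\cdot)\,d\mu$. By Feldman–Moore [FM], $N$ is the twisted algebra of a countable nonsingular Borel equivalence relation on $X$. We use the following facts, discarding invariant null sets as needed.

- Each $T\in N$ is a measurable field of operators $T^x$ on $\ell^2([x])$, where $[x]$ is the class of $x$. The algebra $A$ acts diagonally, and $E(T)(x)=T^x(x,x)$.
- For equivalent $x,y$, the operators $T^x$ and $T^y$ are conjugate by a diagonal unitary. So principal minors and products along closed walks do not depend on the base point.
- Normalizing unitaries act as weighted permutations, and they implement the full group.

The Radon–Nikodym cocycle gives weights $w_x:[x]\to(0,\infty)$ with $w_x(x)=1$ and $w_x=w_x(y)w_y$. They satisfy the mass transport identity
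$$\int\sum_{y\in[x]}F(x,y)\,d\mu(x)=\int\sum_{y\in[x]}F(y,x)w_x(y)\,d\mu(x).\tag{7}$$

Call $T$ *banded* if its off-diagonal entries are supported on a bounded-degree Borel graph on whose edges $w_x(y)$ is bounded. Banded elements form a $*$-algebra containing $A$. It is strongly dense, since each normalizing unitary $v$ has banded cut-downs $ve_n$ with $e_n\uparrow1$.

**Proposition 6.** Let $T_1,\dots,T_m$ be banded self-adjoint contractions with $E(T_l)=0$, and fix a common graph for them. Let $r\geq2$ and $\delta>0$. There is a rule assigning to every Borel labelling $\omega:X\to\mathbb Z/r$ a Borel colouring $c_\omega:X\to\mathbb Z/r$, with the following properties.

- (a) The partition $P_\omega$ into colour classes satisfies $\rho_\beta(E_{P_\omega}(T_l))<\delta$ for all $l$, where $\beta=8\sqrt{m/r}+4/r$.
- (b) The colour $c_\omega(x)$ is a Borel function of $x$ and of the labels in a ball of fixed radius about $x$. Adding $1$ to all these labels adds $1$ to the colour.

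*Proof.* Put $k=2m$ and $T_{m+l}=-T_l$. Then $\beta=2k\lambda_0$. Choose $\lambda>\lambda_0$ with $2k(\lambda-\lambda_0)<\delta/2$. Let $L\ge1$ bound the cocycle on edges. Take $g$ from Proposition 5, for a $\gamma$ to be chosen at the end.

*Step 1: the energy.* Suppose $b(S,y;w)$ is a Borel function of a cluster $S$, a point $y\in S$ and the weights. Suppose it is homogeneous of degree one in $w$, with $b(S,y;w_y)$ bounded. Applying (7) to $F(x,y)=\sum_{S\ni x,y}b(S,x;w_x)/|S|$ gives
$$\int\sum_{S\ni x}b(S,x;w_x)\,d\mu(x)=\int\sum_{S\ni x}\frac1{|S|}\sum_{y\in S}b(S,y;w_x)\,d\mu(x).\tag{8}$$

For a Borel profile $a$ on $X$, define
$$\mathcal E(a)=\int\sum_{S\ni x}\frac{J_S(a;w_x)}{|S|}\,d\mu(x).$$
Then $\mathcal E(0)=0$.

Call a Borel set $Y$ *sparse* if its distinct points are at graph distance greater than $R$. Suppose $a$ and $a'$ agree outside a sparse set $Y$. Each cluster meets $Y$ at most once. Assign the change in $J_S$ to that point and use (8) and (6). This gives
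$$\mathcal E(a')-\mathcal E(a)=\int_Y\big(D_g(x,a'(x);a)-D_g(x,a(x);a)\big)\,d\mu(x),\tag{9}$$
where $D_g$ is computed in the finite ball of radius $R$ about $x$.

*Step 2: freezing one piece at a time.* A Borel graph of bounded degree has a finite proper Borel colouring [KST]. Apply this to the $R$th power of our graph to split $X$ into sparse sets $X_1,\dots,X_t$. Starting from $a=0$, make three sweeps. Each sweep updates $X_1,\dots,X_t$ in turn.

1. Change $a(x)$ from $0$ to $\bar\alpha$.
2. Change $a(x)$ from $\bar\alpha$ to $\alpha^j$, where $j$ minimizes $D_g(x,\alpha^j;a)$ for the current profile. Take the first minimizer in the order $\omega(x),\omega(x)+1,\dots$, and set $c_\omega(x)=j$.
3. For a fixed $l\le k$, change $a(x)$ from $\alpha^{c_\omega(x)}$ to $\alpha^{c_\omega(x),l}$.

The colouring does not depend on $l$. It satisfies (b), with radius $tR$, because $Z_a$ is invariant under permuting the colours. By (9) and (P1)–(P3), each sweep raises the energy by at most $\gamma$. So the final profile $a^l$ satisfies $\mathcal E(a^l)\le3\gamma$.

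*Step 3: reading off the spectrum.* Put $B=\frac1{2k}E_{P_\omega}(T_l)$. On each finite subset of a class, $Z_{a^l}(u)=\det(1-\operatorname{diag}(u)B)$. Thus $J_S(a^l;w)$ is the contribution to $\int_0^\infty\operatorname{tr}g(d_s^{1/2}Bd_s^{1/2})\,ds$ of the closed walks with vertex set $S$.

Let $B_{x,s}=d_s^{1/2}B^xd_s^{1/2}$, using the weights $w_x$. Assign each closed walk to its starting point. By (8),
$$\int\!\!\int_0^\infty g(B_{x,s})(x,x)\,ds\,d\mu(x)=\mathcal E(a^l)\le3\gamma .$$
Let $h(\theta)=\lambda^2(\theta-1)_+^2$, so that $0\le h\le1_{[1,\infty)}$ on $I$. Since $B_{x,s}^2(x,x)\le(\lambda+s/L)^{-2}$, property (P4) gives
$$\int\!\!\int_0^\infty h(B_{x,s})(x,x)\,ds\,d\mu(x)\le4(3+L/\lambda)\gamma.\tag{10}$$

On the ball of radius $n$ about $x$ we have $|d_s-1/\lambda|\le sL^n/\lambda^2$. Approximate $h$ uniformly on $I$ by polynomials. For each $\delta'>0$ this yields $s_0>0$, depending only on $\delta',L,\lambda$, such that
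$$|h(B_{x,s})(x,x)-h(B^x/\lambda)(x,x)|\le\delta'\qquad(0\le s\le s_0).$$
Restricting (10) to $s\le s_0$, we get
$$\varphi\big((B-\lambda)_+^2\big)\le\delta'+4(3+L/\lambda)\gamma/s_0 .$$
Choose $\delta'$ small, and then $\gamma$ small. The estimate holds for both $T_l$ and $-T_l$, so $\rho_{2k\lambda}(E_{P_\omega}(T_l))<\delta/2$. This proves (a). ∎

## 5. Proof of Theorem B

### 5.1 Reductions

On bounded sets, $\|\cdot\|_\varphi$ induces the strong topology. The maps $E_P$ are orthogonal projections on $L^2(M,\varphi)$ that decrease under refinement. Since $A'\cap M=A$, we have $E_P(y)\to E(y)$ strongly.

We may assume that $M_*$ is separable. To see this, build a countable unital $*$-algebra over $\mathbb Q[i]$ that contains the $x_l$ and is closed under $E$. Arrange that for each of its elements $y$, it contains partitions making $\|E_P(y)-E(y)\|_\varphi$ arbitrarily small. Its weak closure $M_0$ has separable predual and satisfies $E(M_0)=A\cap M_0$. By approximation, any $y\in M_0$ commuting with $A\cap M_0$ equals $E(y)$. So $A\cap M_0$ is a MASA in $M_0$, and we may work there.

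Write $A=L^\infty(X,\mu)$. Fix increasing finite Borel partitions $P_n$ that separate points. Then $E_{P_n}(y)\to E(y)$ strongly.

Let $N$ be generated by the unitaries normalizing $A$. The modular group of $\varphi$ fixes $A$ pointwise, so it preserves $N$. By [T] there is a $\varphi$-preserving expectation $E_N$. The inclusion $A\subset N$ is Cartan. The space $M^\circ=\ker E_N$ is a self-adjoint, weak\*-closed $N$-bimodule.

Every partial isometry $v$ with $vAv^*\subset A$ and $v^*Av\subset A$ belongs to $N$. Indeed, its part over the fixed points of the induced map lies in $A$. The rest splits into countably many pieces with orthogonal source and range, and each piece extends to a normalizing unitary.

A *word* is a product $Y=c_0a_1c_1\cdots a_\nu c_\nu$ with fixed $c_i\in M$ and variable contractions $a_i\in A$. Right multiplication by $a_i$ contracts $\|\cdot\|_\varphi$, and right multiplication by $c_i$ preserves strong convergence. Therefore:

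**(U)** If $t_n\to0$ strongly and boundedly, then $\|t_nY\|_\varphi\to0$ uniformly in the $a_i$.

**Lemma 7.** For $b\in M$, put $h_n(b)=\max_{e\in P_n}E(b^*eb)$. If $b\in M^\circ$, then $h_n(b)\downarrow0$ almost everywhere.

*Proof.* Let $h(b)$ be the decreasing limit, and suppose $h(b)\ne0$. Disintegrate $E(b^*ab)(x)=\int a\,d\kappa_x$. Then $h(b)(x)$ is the largest mass of an atom of $\kappa_x$. Choose a Borel map $\vartheta:X\to X$ selecting an atom of $\kappa_x$ wherever one exists.

The elements $\sum_{e\in P_n}e\,b\,(e\circ\vartheta)$ are bounded by $\|b\|$. They are the images of $b$ under decreasing orthogonal projections of $L^2(M,\varphi)$. So they converge strongly to some $c\in M^\circ$, and
$$\|c\|_\varphi^2=\int\kappa_x(\{\vartheta x\})\,d\mu(x)>0,\qquad ac=c\,(a\circ\vartheta)$$
for all bounded Borel $a$. The second relation shows that $cAc^*$ commutes with $A$. Hence $cAc^*\subset A$.

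If $h(c^*)=0$, then
$$cE_{P_n}(c^*c)c^*=\sum_{e\in P_n}(cec^*)^2\le h_n(c^*)\,cc^*\to0.$$
This gives $cE(c^*c)^{1/2}=0$, hence $E(c^*c)^2=0$, contradicting $c\neq0$.

So $h(c^*)\ne0$. The same construction applied to $c^*$ gives $0\ne d\in M^\circ$ with $dAd^*\subset A$. The element $d$ inherits the relation $da=(a\circ\vartheta)d$ from $c^*$, so also $d^*Ad\subset A$. By polar decomposition $d\in N$, a contradiction. ∎

**Lemma 8.** Let $b\in M^\circ$ and let $Y_1,Y_2$ be words. Then
$$W_n=\sum_{e,e'\in P_n}e'Y_1\,e\,b\,e'\,Y_2e$$
is uniformly bounded, and $\|W_n\|_\varphi\to0$ uniformly in the variables of the words.

*Proof.* Let $s,s'\in A$ have independent uniform phases on the atoms of $P_n$. Then $W_n=\mathbb E(s'Y_1sbs'^*Y_2s^*)$, which gives boundedness.

The summands of $W_n$ are orthogonal in $L^2(M,\varphi)$. So for $n\ge n_0$,
$$\begin{aligned}\|W_n\|_\varphi^2&\le\|Y_1\|^2\sum_{e\in P_n}\varphi\big(eY_2^*E_{P_n}(b^*eb)Y_2e\big)\\&\le\|Y_1\|^2\sum_{e\in P_{n_0}}\varphi\big(eY_2^*E_{P_n}(b^*eb)Y_2e\big).\end{aligned}$$
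In the second step we enlarged the inner $e$ to the atom of $P_{n_0}$ containing it.

By (U), replacing $E_{P_n}$ by $E$ in the last sum makes an error that tends uniformly to $0$ as $n\to\infty$. The resulting sum is at most $\varphi(Y_2^*h_{n_0}(b)Y_2)$. By Lemma 7 and (U), this tends uniformly to $0$ as $n_0\to\infty$. ∎

### 5.2 Random labels

Let $\omega_n:X\to\mathbb Z/r$ take independent uniform values on the atoms of $P_n$. Put $u_n=e^{2\pi i\omega_n/r}\in A$. A *monomial* is a sequence of random elements of $A$ of the form
$$f=a\prod_{t=1}^{\tau}v_tu_n^{k_t}v_t^*,\qquad \tau\ge1,\quad k_t\not\equiv0\pmod r.$$
Here each $v_t$ is a normalizing unitary, acting on $A$ by composition with a transformation $g_t$. The coefficient $a\in A$ is supported where $g_1x,\dots,g_\tau x$ are distinct.

Let $\mathcal F^\circ$ be the span of the monomials. It is self-adjoint and invariant under conjugation by normalizing unitaries. Splitting $X$ according to coincidences among the points $g_tx$ shows that $A+\mathcal F^\circ$ is an algebra.

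**Lemma 9.** Let $\nu\ge1$, $f_1,\dots,f_\nu\in\mathcal F^\circ$, $b_1,\dots,b_{\nu-1}\in M^\circ$ and $b_0,b_\nu\in M$. Then
$$\mathbb E\,\varphi(b_0f_1b_1\cdots f_\nu b_\nu)\to0\qquad(n\to\infty).$$

*Proof.* Assume the $f_i$ are monomials. Consider the finite set of occurrences of powers of $u_n$ in the product. For a set partition $\pi$ of these occurrences, define $\Lambda_\pi$ as follows: assign an atom of $P_n$ to each block, replace each occurrence by the atom of its block, apply $\varphi$, and sum over all assignments.

Expand each power of $u_n$ over the atoms. The expected scalar coefficient depends only on which atoms coincide, and it vanishes if some atom occurs exactly once. By Möbius inversion, our expectation is a linear combination of the $\Lambda_\pi$ with $\pi$ having no singletons. The coefficients do not depend on $n$. Fix such a $\pi$.

For a block of size $h$, we have $\sum_ee^{\otimes h}=\mathbb E(s_1\otimes\dots\otimes s_h)$. Here $s_1,\dots,s_{h-1}$ have independent uniform phases on the atoms, and $s_h=(s_1\cdots s_{h-1})^*$. So $\Lambda_\pi$ is an average of values of $\varphi$ on words.

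This average is unchanged if we insert an atom $e$ at two occurrences in the same block and sum over $e$, since that constraint already holds. We may make several such insertions.

Suppose a block contains two occurrences $t,t'$ in the same $f_i$. Insertion produces the factor $a\sum_e(e\circ g_t)(e\circ g_{t'})$. This tends strongly to $0$ because the $P_n$ separate points. So $\Lambda_\pi\to0$ by (U).

Otherwise, every $f_i$ shares a block with another monomial. Let $f_{i+1}$ be the first one that shares a block with an earlier monomial. Then $f_i$ shares a block with a later monomial. Make the insertions for both links. The factors within a monomial commute, so we can move the relevant projections in $f_i$ and $f_{i+1}$ next to $b_i$.

This expresses $\Lambda_\pi$ as an average of terms $\varphi(Y_0W_nY_3)$. Here $Y_0,Y_3$ are words, and $W_n$ is as in Lemma 8 with $b=v^*b_iv'\in M^\circ$ for normalizing unitaries $v,v'$. Lemma 8 and (U) give $\Lambda_\pi\to0$. ∎

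**Lemma 10.** For any rule satisfying Proposition 6(b), and any self-adjoint $b\in M^\circ$,
$$\mathbb E\,\varphi\Big(\big(|E_{P_{\omega_n}}(b)|-2\|b\|/\sqrt r\big)_+^2\Big)\to0 .$$

*Proof.* Let $p_j$ be the random sequence of indicators of colour $j$. The graph has bounded degree, so finitely many elements of the full group enumerate its balls of a given radius. Fourier expansion in the labels gives $p_j\in A+\mathcal F^\circ$. The constant term is $1/r$, by the symmetry in Proposition 6(b). Thus $p_j-1/r\in\mathcal F^\circ$.

Consider the $*$-algebra of bounded random sequences generated by $M$ and $(u_n)$. Give it the state $\lim_{\mathcal U}\mathbb E\varphi$, for any free ultrafilter $\mathcal U$. Work in its GNS representation, with cyclic vector $\Omega$.

Let $H_1$ be the closed span of the vectors $f_1b_1\cdots f_\nu b_\nu\Omega$, with letters as in Lemma 9. Let $H_2$ be the closed span of $M\Omega$ and $M^\circ H_1$. Lemma 9 gives $H_1\perp H_2$. By definition,
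$$M^\circ H_1\subset H_2,\qquad H_1=\overline{\operatorname{span}}\ \mathcal F^\circ H_2 .$$

Normalizing unitaries preserve $H_1$, because $vf_1b_1=(vf_1v^*)(vb_1)$. By Kaplansky density and (U), $NH_1\subset H_1$. Since $M=N+M^\circ$, the space $H_1\oplus H_2$ is invariant under $M$. It is also invariant under the algebra $A+\mathcal F^\circ$. So it is the whole space.

Let $\Pi$ be the projection onto $H_2$. Then $\Pi p_j\Pi=\Pi/r$ and $b=\Pi b+(1-\Pi)b\Pi$. Therefore
$$\|p_jbp_j\|\le2\|b\|\,\|p_j\Pi\|=2\|b\|/\sqrt r.$$
The same bound holds for the orthogonal sum $\sum_jp_jbp_j$. Polynomial approximation gives the assertion along $\mathcal U$, and $\mathcal U$ was arbitrary. ∎

### 5.3 Conclusion

Write $x_l-E(x_l)=2t_l+b_l$, where $b_l=x_l-E_N(x_l)$. Then $b_l\in M^\circ$ and $\|b_l\|\le2$. Each $t_l\in N$ is a self-adjoint contraction with $E(t_l)=0$.

By Kaplansky density, $t_l$ is a strong limit of banded self-adjoint contractions $T$, and $E(T)\to0$ strongly. Replace $T$ by $e(T-E(T))e/(1+\tau)$, where $e=1_{[0,\tau]}(|E(T)|)$ and $\tau>0$ is small. For any $\delta>0$, this gives banded self-adjoint contractions $T_l$ with $E(T_l)=0$ and $\|t_l-T_l\|_\varphi<\delta$.

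Take the rule of Proposition 6 for these $T_l$. By Lemma 10, some outcome $\omega$ of some $\omega_n$ satisfies $\rho_{4/\sqrt r}(E_{P_\omega}(b_l))<\delta$ for all $l$. Proposition 6(a) holds for every labelling, so it holds for this one. Since
$$2\big(8\sqrt{m/r}+4/r\big)+4/\sqrt r\le20\sqrt{m/r}+8/r=\beta,$$
we obtain $\rho_\beta(E_{P_\omega}(x_l)-E(x_l))<5\delta$. This proves Theorem B. ∎

## 6. MASAs with no central normal state

A state $\varphi$ is *$A$-central* if $\varphi(ay)=\varphi(ya)$ for all $a\in A$ and $y\in M$.

**Proposition 11.** Suppose $M$ has no $A$-central normal state. Let $x_1,\dots,x_m$ be self-adjoint contractions, $\psi$ a normal state, $n\ge1$ and $\delta>0$. There are a partition $P=(p_1,\dots,p_n)$, contractions $a_l\in A$ and a projection $q$ with $\psi(1-q)<\delta$, such that for all $l,j$,
$$\|q(E_P(x_l)-a_l)q\|\le\tfrac1n+\delta,\qquad\|qp_jq\|\le\tfrac1n+\delta .$$

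*Proof.* Use the standard form of $M$ [H], with its left and right actions. Let $\xi$ be the vector in the positive cone representing $\psi$. The sesquilinear form $\langle y\xi z^*,\xi\rangle$ is positive. Write $\|y\|_\#^2=\langle y\xi y^*,\xi\rangle$. For self-adjoint $y$ we have $\|y\|_\#\le\|y\xi\|$. Cauchy–Schwarz against $1$ gives
$$\|c\xi\|^2\le\|c^*c\|_\#=\|c\xi c^*\|\qquad(c\in M).\tag{11}$$

*Step 1: small seminorm gives a small compression.* Let $y_i$ be finitely many self-adjoint elements with $\sum\|y_i\|_\#^2\le\gamma^2$. Put $\eta=\sum y_i\xi y_i$. Write $\xi-\eta=\zeta_+-\zeta_-$, with $\zeta_\pm$ in the cone and having orthogonal supports. Let $e$ be the support of $\zeta_+$.

The vector $\xi-\zeta_+=\eta-\zeta_-$ has squared norm
$$\langle\xi-\zeta_+,\eta-\zeta_-\rangle\le\langle\xi,\eta\rangle\le\gamma^2 .$$
Hence $\|(1-e)\xi\|\le\gamma$ and $\|e\eta\|\le\gamma$. The norm is monotone on the cone, so (11) gives $\|ey_i\xi\|^2\le\|e\eta e\|\le\gamma$.

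Put $q=e\,1_{[0,\delta^2]}\big(\sum(ey_ie)^2\big)$. Then $\|qy_iq\|\le\delta$ for all $i$, and
$$\psi(1-q)\le\gamma^2+\delta^{-2}\sum_i(\sqrt\gamma+\gamma\|y_i\|)^2.\tag{12}$$

*Step 2: a random partition.* As a partition $Q$ is refined, the maps $\zeta\mapsto\sum_{e\in Q}e\zeta e$ form a decreasing net of orthogonal projections. A unit vector fixed by all of them would define an $A$-central normal state. So they converge strongly to $0$. Given $\tau>0$, choose a partition $Q_0$ such that $\xi_0=\sum_{e\in Q_0}e\xi e$ has norm at most $\tau$.

Let $(\tilde a_l)_l$ be a weak\* cluster point of the net $(E_Q(x_l))_l$. Each $\tilde a_l$ is a self-adjoint contraction in $A'\cap M=A$. By Mazur's theorem, there is a finitely supported random partition $Q$ refining $Q_0$ such that
$$\|(\mathbb E\,E_Q(x_l)-\tilde a_l)\xi\|\le\tau\qquad\text{for all }l.$$

Independently for each $e\in Q_0$, draw a copy of $Q$ and give its atoms under $e$ independent uniform colours in $\{1,\dots,n\}$. Let $P$ be the resulting partition by colour. Then
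$$\mathbb Ep_j=\tfrac1n,\qquad\mathbb E\,E_P(x_l)=\tfrac1nx_l+(1-\tfrac1n)\mathbb E\,E_Q(x_l).$$

Let $Z$ be either $p_j-\frac1n$ or $E_P(x_l)-\mathbb E\,E_P(x_l)$, so $\|Z\|\le2$. For $e,f\in Q_0$, the corner $eZf$ depends only on the draws at $e$ and $f$. Its average over either draw is zero. Thus corners belonging to different sets $\{e,f\}$ are uncorrelated, and
$$\mathbb E\|Z\|_\#^2\le2\,\mathbb E\sum_{e,f\in Q_0}\|eZf\|_\#^2=2\,\mathbb E\langle Z\xi_0Z,\xi_0\rangle\le8\tau^2 .$$

So for some outcome, the $n+m$ self-adjoint elements
$$p_j-\tfrac1n,\qquad E_P(x_l)-\tfrac1nx_l-(1-\tfrac1n)\tilde a_l$$
all have seminorm $O(\tau)$, with a constant depending only on $n$ and $m$. Their norms are at most $2$. Take $\tau$ small, apply Step 1 and (12), and put $a_l=(1-\frac1n)\tilde a_l$. ∎

## 7. Proof of Theorem A

Discard zero elements and normalize $\|x_l\|=1$. Put $r=\lceil441m\varepsilon^{-2}\rceil$ and $n=\lfloor1/\varepsilon\rfloor+1$. Then
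$$r+n+1\le450m\varepsilon^{-2},\qquad\varepsilon_0:=\max\big(20\sqrt{m/r}+8/r,\ 1/n\big)<\varepsilon .$$
Fix a normal state $\psi$ and $0<\delta<(\varepsilon-\varepsilon_0)/2$.

The supports of $A$-central normal states lie in $A'\cap M=A$, and they are closed under countable suprema. Let $z$ be the supremum of all of them. Choose such a state $\varphi$ whose support $z_0$ satisfies $\psi(z-z_0)=0$. Put $z_1=1-z$. Zero corners are omitted below.

**The corner $z_0$.** The state $\varphi$ is faithful on $z_0Mz_0$, and $Az_0$ lies in its centralizer. By [T] there is a $\varphi$-preserving expectation $E$ onto $Az_0$. Put $a_l^0=E(z_0x_lz_0)$. Choose a partition $P'$ of $z_0$ such that each $a_l^0$ is within $\delta$ in norm of the span of $P'$.

Theorem B gives a partition $P^0$ of $z_0$ with at most $r$ members such that
$$E_{P^0}(z_0x_lz_0)-a_l^0=y_l+d_l .$$
Here $y_l,d_l$ are self-adjoint, $\|y_l\|\le\varepsilon_0$, and $\|d_l\|_\varphi$ is as small as we wish.

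Let $P''$ be the common refinement of $P^0$ and $P'$. By the pinching inequality,
$$D:=r|P'|\,E_{P''}\Big(\sum_l d_l^2\Big)\ge\sum_l d_l^2.$$
Let $q_0=1_{[0,\delta^2]}(D)$, computed in the corner. It commutes with $P''$, and $\|d_lq_0\|\le\delta$. Moreover,
$$\varphi(z_0-q_0)\le r|P'|\delta^{-2}\sum_l\|d_l\|_\varphi^2 .$$
Since $\varphi$ is faithful on the corner, we can arrange that $\psi(z_0-q_0)<\delta$.

**The corner $z_1$.** This corner has no $Az_1$-central normal state. Proposition 11 gives a partition $P^1$ of $z_1$ with $n$ members, contractions $a_l^1$, and a projection $q_1$ with $\psi(z_1-q_1)<\delta$.

**Part 1.** Put
$$P=P^0\cup P^1\cup\{z-z_0\},\qquad q=q_0+q_1,\qquad a_l=a_l^0+a_l^1.$$
Then $\|a_l\|\le1$, $\psi(1-q)<2\delta$, and $\|q(E_P(x_l)-a_l)q\|\le\varepsilon_0+\delta<\varepsilon$. Since $\delta$ can be arbitrarily small, part 1 follows.

**Part 2.** Define self-adjoint contractions
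$$x_l'=qx_lq+(z_0-q_0)a_l^0(z_0-q_0).$$
We estimate $E_P(x_l')-a_l^0$ on each corner.

- On $z_0$, it equals $q_0(y_l+d_l)q_0$ minus the off-diagonal part of $a_l^0$ with respect to $q_0$. That part has norm at most $\delta$, because $q_0$ commutes with $P'$.
- On $z_1$, its norm is at most $\max_{p\in P^1}\|q_1pq_1\|\le\varepsilon_0+\delta$.
- On $z-z_0$, it is zero.

Thus $\|E_P(x_l')-a_l^0\|\le\varepsilon_0+2\delta$.

Letting $\psi$ and $\delta$ vary gives a net along which $q\to1$ strongly and $\delta\to0$. Since $z_0-q_0\le1-q$, we have $x_l'\to x_l$ strongly. Hence $\|x_l'\|\to1$. Put $a_l'=\|x_l'\|a_l^0$. Then $\|a_l'\|\le\|x_l'\|$, and eventually, for every $l$,
$$\|E_P(x_l')-a_l'\|\le\varepsilon_0+2\delta+1-\|x_l'\|\le\varepsilon\|x_l'\| .$$
This proves Theorem A. ∎

The constant $450$ is not sharp. The exact error $2\sqrt{r-1}/r$ proposed in [PV2] for one operator of zero expectation is not established here.
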